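\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremBis}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
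\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Growth in mean of Sobolev norms under the 2D Euler flow]{Growth in Mean of Sobolev Norms for Gaussian Data under the 2D Euler Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Euler equations on $\TT^2$ with Gaussian initial vorticity having independent Fourier coefficients. As a weak form of \v{S}ver\'ak's conjecture, Bedrossian and Latocca conjectured that the expected $H^s$ norm of the vorticity tends to infinity with time. We prove this for every $s>0$, with the lower bound $\exp(t^{\theta})$ for any $\theta<2/3$. The result holds for all such measures on $H^\sigma$, $\sigma>7$, whose variances are bounded below by a stretched exponential. We also show that, at times polylogarithmic in $\Lambda$, the mean enstrophy above wavenumber $\Lambda$ is $\Lambda^{-o(1)}$. The growth comes from rare data close to a stable shear flow, on which two neutral waves create a thick horseshoe.
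\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{The 2D Euler equations and the loss of compactness}

Let $\TT=\RR/2\pi\ZZ$ and write $z=(x,y)$ for a point of $\TT^2$. The vorticity $\Omega$ of an ideal fluid on $\TT^2$ has zero mean and solves
\begin{equation}\label{eq.euler}\tag{E}
\partial_t\Omega+u\cdot\nabla\Omega=0,\qquad u=\nabla^\perp\Delta^{-1}\Omega,\qquad \Omega(0)=\Omega_0,
\end{equation}
where $\nabla^\perp=(-\partial_y,\partial_x)$. Bounded data give a unique global solution \cite{Yud63}. This solution is $C^1$ if $\Omega_0$ is $C^1$, and all its $L^q$ norms are conserved.

The enstrophy $\norm{\Omega}_{L^2}^2$ is therefore constant, but it is expected to move to finer and finer scales. \v{S}ver\'ak's conjecture states that generic orbits are not precompact in $L^2$; see \cite{DE23}. It would force the $H^s$ norm to be unbounded for every $s>0$. Small values of $s$ are the most significant ones, because they measure how much enstrophy has reached small scales. Higher norms can already be made large by a single thin filament.

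\subsection{Random initial data}

We use the setting of Bedrossian and Latocca \cite{BL}. Let $(g_n)_{n\in\ZZ^2\setminus\{0\}}$ be standard complex Gaussian variables, independent apart from the relation $g_{-n}=\overline{g_n}$. Let $h^\sigma$ be the Hilbert space of real sequences $(a_n)_{n\in\ZZ^2}$ with $a_0=0$, $a_{-n}=a_n$ and
\[
\norm{(a_n)}_{h^\sigma}^2=\sum_n\langle n\rangle^{2\sigma}a_n^2<\infty,\qquad \langle n\rangle=(1+|n|^2)^{1/2}.
\]
For $(a_n)\in h^\sigma$ with $\sigma>0$, the random field
\begin{equation}\label{eq.data}
\Omega_0^\omega(z)=\sum_{n\neq0}a_ng_n^\omega e^{in\cdot z}
\end{equation}
is almost surely continuous and in $H^\sigma$. We denote by $\Omega^\omega(t)$ the corresponding solution of \eqref{eq.euler}.

By an expansion at short times, it is shown in \cite{BL} that for $\sigma>3$ the law of \eqref{eq.data} is generically not invariant. The question behind that work concerns long times. In \cite[Section~1.3]{BL} it is conjectured that, except for measures carried by steady states,
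\begin{equation}\label{eq.conj}
\lim_{t\to\infty}\EE\norm{\Omega^\omega(t)}_{H^s}=+\infty .
\end{equation}
This is presented there as a weak version of \v{S}ver\'ak's conjecture, and as being far out of reach. We prove it under the following hypothesis.

\begin{assumption}\label{assump.an}
The sequence $(a_n)$ belongs to $h^\sigma$ for some $\sigma>7$, and there are $c>0$ and $\gamma\in(0,1)$ such that $|a_n|\ge c\,e^{-|n|^\gamma}$ for all $n\ne0$.
\end{assumption}

For example, one can take $a_n=\langle n\rangle^{-r}$ with $r>8$, or $a_n=e^{-|n|^\gamma}$, for $n\neq 0$. In the second case the data are smooth. No smallness, symmetry or genericity is required.

\subsection{Main results}

Expectations of norms take values in $[0,+\infty]$.

\begin{theoremBis}[Growth in mean]\label{thm.main}
Suppose that Assumption~\ref{assump.an} holds. Let $s>0$, $q>0$ and $0<\theta<2/3$. Then for all sufficiently large $t$,
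\[
\EE\norm{\Omega^\omega(t)}_{H^s}^q\ge\exp(t^\theta).
\]
In particular \eqref{eq.conj} holds for every $s>0$.
\end{theoremBis}

This follows from a statement in $L^2$. Let $\Pi_{>\Lambda}$ be the projection onto the Fourier modes $|n|>\Lambda$.

\begin{theoremBis}[Enstrophy at small scales]\label{thm.tail}
Suppose that Assumption~\ref{assump.an} holds. Let $\frac2{\sigma-4}<\theta_1<\theta_2<\frac23$ and $\kappa>0$. Then for all sufficiently large $t$ and all $\Lambda\in[\exp(t^{\theta_1}),\exp(t^{\theta_2})]$,
\[
\PP\Big(\norm{\Pi_{>\Lambda}\Omega^\omega(t)}_{L^2}\ge\Lambda^{-\kappa}\Big)\ge\Lambda^{-\kappa}.
\]
\end{theoremBis}

Together with the conservation of enstrophy, Theorem~\ref{thm.tail} gives
\[
\sup_{t\ge0}\EE\norm{\Pi_{>\Lambda}\Omega^\omega(t)}_{L^2}^2=\Lambda^{-o(1)}\qquad\text{as }\Lambda\to\infty,
\]
whereas this quantity is $O(\Lambda^{-2\sigma})$ at $t=0$. The exponent zero is the one of the Batchelor--Kraichnan spectrum \cite{Kra67,Bat69}, which puts comparable enstrophy in every dyadic shell.

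Both theorems rest on a deterministic result. It says that an exponentially fine transfer of enstrophy survives every polynomially small perturbation of the data.

\begin{theoremBis}[Robust transfer of enstrophy]\label{thm.det}
Let $N\ge25$ be an odd integer and let $\eps,\gamma\in(0,1)$. There are mean-zero functions $\overline\Omega_J$, defined for all large integers $J$, such that
\begin{equation}\label{eq.gevrey}
\sup_J\sum_ne^{2|n|^\gamma}\big|\widehat{\overline\Omega_J}(n)\big|^2<\infty
\end{equation}
and the following holds. If $\Omega_0\in C^1(\TT^2)$ has zero mean and $\|\Omega_0-\overline\Omega_J\|_{L^\infty}\le J^{-4-5\eps}$, then the solution of \eqref{eq.euler} satisfies
\[
\norm{\Pi_{>(N/8)^J}\,\Omega(T)}_{L^2}\ge8^{-J}\qquad\text{at time } T=J^{2+\eps}.
\]
\end{theoremBis}

At lower regularity we obtain growth along a sequence of times, for measures that are generic in the sense used in \cite{BL}.

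\begin{corollary}[Generic measures]\label{cor.generic}
Let $\sigma>0$. For all $(a_n)$ in a dense $G_\delta$ subset of $h^\sigma$, and for all $s>0$ and $0<\theta<2/3$,
\[
\limsup_{t\to\infty}\,e^{-t^\theta}\,\EE\norm{\Omega^\omega(t)}_{H^s}=+\infty.
\]
\end{corollary}

\begin{remark}
The lower bounds come from events whose probability tends to zero. We do not prove the almost sure form of \v{S}ver\'ak's conjecture, also stated in \cite{BL}, and we do not prove \eqref{eq.conj} for a given measure outside Assumption~\ref{assump.an}. We have no reason to think that $7$ and $2/3$ are optimal.

The growth is not an artifact of the unbounded support of the Gaussian law. If $\sigma>8$ and $\theta_2<1/2$, the data used in the proof of Theorem~\ref{thm.tail} tend to zero in $L^\infty$ as $t\to\infty$.
\end{remark}

\begin{remark}
Let $\mu_t$ be the law of $\Omega^\omega(t)$. The quantitative quasi-invariance considered in \cite{BL} is a bound $\mu_t(E)\le\mu_0(E)^{(1+|t|^\eta)^{-\alpha}}$ for all measurable $E$. Applied to complements of balls, it makes $\EE\norm{\Omega^\omega(t)}_{H^\sigma}$ grow at most polynomially. By Theorem~\ref{thm.main}, it fails for every measure satisfying Assumption~\ref{assump.an}.
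\end{remark}

Here is the mechanism. We construct a shear flow that is stable in the sense of Arnold and carries two neutral waves with almost the same speed. The vorticity of the shear is constant near their critical level. If the waves have amplitude $\delta$, they stir a layer of width $\sqrt\delta$ on the time scale $\delta^{-1/2}$. An energy estimate shows that they persist for a time almost $\delta^{-1}$, which allows $J\approx\delta^{-1/2}$ stirring periods.

Each period acts on the layer like a horseshoe with $N$ strips and Lipschitz constant at most $7N$. The frequency of a weak vorticity marker is thus multiplied by about $N$, while its $L^2$ norm loses only a factor independent of $N$. For large $N$, the gain wins in any given $H^s$. Finally, the Gaussian field comes polynomially close to such data with probability $e^{-o(J)}$, which is negligible against this gain.

\subsection{Related literature}

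\subsubsection{Gaussian measures}
Liu \cite{Liu26} recently classified the invariant measures of the form \eqref{eq.data} for all $\sigma>0$: they are carried by shear or cellular flows. Non-invariance alone gives no information on the size of $\Omega^\omega(t)$ at large times.

\subsubsection{Creation of small scales}
Individual solutions with growing derivatives were constructed on the torus by Denisov \cite{Den09} and Zlato\v{s} \cite{Zla15}, in the disk by Kiselev and \v{S}ver\'ak \cite{KS14}, and in the plane by Chen and Zhang \cite{CZ26}. Open sets of data with gradient growth near stable steady states were found by Nadirashvili \cite{Nad91} and by Drivas, Elgindi and Jeong \cite{DEJ24}. Alazard and Said \cite{AS26} proved that for $s>1$, Baire generic data in $H^s(\TT^2)$ have unbounded $H^s$ norm.

These arguments detect thin filaments. A filament of unit length and amplitude and of width $w$ contributes about $w^{1-2s}$ to the squared $H^s$ norm, which is small when $s<1/2$. Growth for all $s>0$ is known in the regime of nonlinear inviscid damping \cite{BM15,IJ23,MZ24}. Those theorems concern Gevrey perturbations of monotone shear flows in channels, and do not apply to \eqref{eq.data}. To our knowledge, neither \eqref{eq.conj} for small $s$ nor a superpolynomial lower bound for any $s$ was known for these data.

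\subsubsection{Chaotic advection by waves}
The chaos produced by two overlapping resonances goes back to Chirikov \cite{Chi79}. For waves on a shear flow it was studied, formally and numerically, by Pierrehumbert \cite{Pie91}, del-Castillo-Negrete and Morrison \cite{dCM93}, and Ngan and Shepherd \cite{NS97}. The reduction of a phase-modulated pendulum to the standard map is familiar in physics, see for instance \cite{GSZ92}. The horseshoe we use is the anti-integrable one of Aubry and Abramovici \cite{AA90}, and our energy is a regularization of Arnold's quadratic form \cite{Arn66}. What is new here is the realization of this picture in the unforced Euler equations, with an error tolerance large enough for Gaussian measures to see it.

\subsection{Plan of the paper}

Section~\ref{sec.prelim} contains notation and a small ball estimate. In Section~\ref{sec.main} we prove the three theorems from four propositions. The shear flow and its waves are constructed in Section~\ref{sec.spectral}, and their persistence is proved in Section~\ref{sec.perturbative}. The two propositions on the stirring layer are proved in Section~\ref{sec.horseshoe}, and Corollary~\ref{cor.generic} in Section~\ref{sec.generic}.

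\section{Preliminaries}\label{sec.prelim}

\subsection{Notation}

We write $f=\sum_n\hat f(n)e^{in\cdot z}$. The letters $c,C$ denote positive constants that may depend on all fixed parameters, but never on $J$, $t$ or $\Lambda$.

The Biot--Savart operator $\nabla^\perp\Delta^{-1}$ is the convolution with a periodic kernel $\mathcal K$ that is smooth away from the origin. We use the classical bounds $\norm{\mathcal K*f}_{L^\infty}\le C_q\norm f_{L^q}$ for $q>2$, and
\begin{equation}\label{eq.loglip}
|\mathcal K*f(z)-\mathcal K*f(z')|\le C\norm f_{L^\infty}|z-z'|\log\Big(e+\frac1{|z-z'|}\Big).
\end{equation}

A shear flow $u=(U(y),0)$ with $\int_\TT U=0$ is a steady solution with vorticity $-U'$. The linearized equation around it is
\begin{equation}\label{eq.lin}
\partial_tf+U\partial_xf-U''\partial_x\psi=0,\qquad\Delta\psi=f.
\end{equation}

\subsection{Gaussian bounds}

\begin{lemma}\label{lem.ball}
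Let $(a_n)\in h^\sigma$ and $0<\sigma'<\sigma$.
\begin{enumerate}
\item[(i)] For $M\ge1/2$ we have $\EE\norm{\Pi_{>M}\Omega_0^\omega}_{L^\infty}\le CM^{-\sigma'}\norm{(a_n)}_{h^\sigma}$, where $C$ depends only on $\sigma$ and $\sigma'$.
\item[(ii)] Suppose that $\sigma>1$ and that $a_n\neq0$ for $n\ne0$. Then for every real mean-zero function $h$ and every $r\in(0,1/2]$,
\[
-\log\PP\big(\norm{\Omega_0^\omega-h}_{L^\infty}\le r\big)\le C\sum_{n\ne0}\frac{|\hat h(n)|^2}{a_n^2}+Cr^{-2/\sigma'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the part of \eqref{eq.data} with $2^jM<|n|\le2^{j+1}M$. At each point it is a centered Gaussian variable with standard deviation at most $C(2^jM)^{-\sigma}\norm{(a_n)}_{h^\sigma}$. Its expected $L^q$ norm obeys the same bound, with a constant depending on $q$. Bernstein's inequality passes from $L^q$ to $L^\infty$ at the cost of a factor $C(2^jM)^{2/q}$. Taking $q$ large and summing over $j\ge0$ proves (i).

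For (ii), a centered Gaussian measure $\mu$ satisfies $\mu(h+E)\ge e^{-|h|^2/2}\mu(E)$ whenever $E$ is symmetric, where $|h|$ is the Cameron--Martin norm. This follows from the Cameron--Martin formula \cite[Section~2.4]{Bog98} and Jensen's inequality. It therefore suffices to treat $h=0$.

Pick $\sigma''\in(\sigma',\sigma)$ and $M=Cr^{-1/\sigma''}$. By (i), $\norm{\Pi_{>M}\Omega_0^\omega}_{L^\infty}\le r/2$ with probability at least $1/2$. Since $\sum|a_n|<\infty$, the remaining modes contribute at most $r/2$ as soon as $|g_n|\le cr$ for all $|n|\le M$. This second event is independent of the first one and has probability at least $(cr)^{CM^2}$. We conclude because $M^2\log(1/r)\le Cr^{-2/\sigma'}$.
\end{proof}

\section{Proof of the main theorems}\label{sec.main}

\subsection{From Theorem~\ref{thm.det} to Theorems~\ref{thm.main} and~\ref{thm.tail}}

\begin{proof}[Proof of Theorem~\ref{thm.tail}]
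Choose an odd $N\ge25$ such that $\log9\le\frac\kappa2\log(N/8)$. By the conditions on $\theta_1$ and $\theta_2$, we can choose $\eps>0$ small and $\sigma'<\sigma$ so that
\begin{equation}\label{eq.exponents}
4+2\eps-\frac2{\theta_2}<1,\qquad\frac2{\sigma'}\Big(2+4\eps+\frac1{\theta_1}\Big)<1 .
\end{equation}
Let $J$ be the least integer with $(N/8)^J\ge\Lambda$. Then $J$ is comparable to $\log\Lambda$, so $cJ^{1/\theta_2}\le t\le CJ^{1/\theta_1}$. Set
\[
A=\frac{J^{2+\eps}}t,\qquad r=AJ^{-4-5\eps}=\frac{J^{-2-4\eps}}{t},\qquad
\mathcal E=\big\{\|\Omega_0^\omega-A\overline\Omega_J\|_{L^\infty}\le r\big\}.
\]
The function $t'\mapsto A^{-1}\Omega^\omega(t'/A)$ solves \eqref{eq.euler}, and on $\mathcal E$ it satisfies the hypothesis of Theorem~\ref{thm.det}. As $A\ge J^{-C}$, we obtain on $\mathcal E$, for large $t$,
\[
\norm{\Pi_{>\Lambda}\Omega^\omega(t)}_{L^2}\ge A\,8^{-J}\ge9^{-J}\ge\tfrac19\Lambda^{-\kappa/2}\ge\Lambda^{-\kappa}.
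\]
By Lemma~\ref{lem.ball}, \eqref{eq.gevrey} and the lower bound on $|a_n|$,
\[
-\log\PP(\mathcal E)\le CA^2+Cr^{-2/\sigma'}.
\]
By \eqref{eq.exponents} the right-hand side is $o(J)$, that is, $o(\log\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Since $\sigma>7$, there are admissible exponents $\theta_1<\theta_2$ with $\theta_2>\theta$. Take $\kappa$ so small that $q(s-\kappa)-\kappa>0$, and let $\Lambda=\exp(t^{\theta_2})$. Theorem~\ref{thm.tail} gives $\EE\norm{\Omega^\omega(t)}_{H^s}^q\ge c\Lambda^{q(s-\kappa)-\kappa}$, which exceeds $\exp(t^\theta)$ for large $t$.
\end{proof}

\subsection{The four key statements}

Fix $N,\eps,\gamma$ as in Theorem~\ref{thm.det}, and set
\[
R=\frac{\pi N}2+2,\qquad K=4R+2,\qquad L=7N,\qquad B=[-R,R]^2 .
\]
We equip the $(X,Y)$-plane with the maximum norm and consider the inverse standard map
\[
S(X,Y)=(2X-Y+K\sin X,\;X).
\]
Its differential has norm at most $K+3\le L-1$. The first statement describes its horseshoe in a way that tolerates errors.

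\begin{prop}\label{prop.horseshoe}
Let $M_1,\dots,M_J:B\to\RR^2$ be continuous maps such that, for $Z,Z'\in B$,
\begin{equation}\label{eq.admissible}
|M_j(Z)-S(Z)|\le\tfrac12,\qquad|M_j(Z)-M_j(Z')|\le L|Z-Z'|+\tfrac1{16}L^{-J}.
\end{equation}
Then every horizontal segment $[-R,R]\times\{Y\}\subset B$ contains $N^J$ non-overlapping closed intervals $I$ with the following properties.
\begin{enumerate}
\item[(i)] The map $M=M_1\circ\dots\circ M_J$ is defined on $I$, with values in $B$.
\item[(ii)] Write $M=(X_0,Y_0)$. Then $\frac12(X_0+Y_0)\ge\frac14$ on a subinterval of length $\frac18L^{-J}$ at one end of $I$, and $\frac12(X_0+Y_0)\le-\frac14$ on a subinterval of the same length at the other end.
\end{enumerate}
\end{prop}

The second statement finds the map $S$ in the motion of a particle in two waves,
\begin{equation}\label{eq.model}
\frac{\mathrm d\xi}{\mathrm d\tau}=p,\qquad\frac{\mathrm dp}{\mathrm d\tau}=\alpha_1\sin\Big(\frac\xi k-\tau\Big)+\alpha_2\sin\xi .
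\end{equation}
At time $\tau=j\pi$ we use the coordinates
\begin{equation}\label{eq.XY}
X=\xi-\frac\pi2\big(p-(-1)^j\alpha_1\big),\qquad Y=\xi+\frac\pi2\big(p-(-1)^j\alpha_1\big).
\end{equation}
Let $S_j$ be the flow of \eqref{eq.model} from time $j\pi$ back to time $(j-1)\pi$, written in these coordinates. It depends only on the parity of $j$.

\begin{prop}\label{prop.kick}
There are $\alpha_1,\alpha_2>0$ such that, for all sufficiently large $k$ and all $j$, we have $|S_j-S|+|DS_j-DS|\le\frac14$ on $B$.
\end{prop}

The third statement provides the two waves.

\begin{prop}\label{prop.modes}
For every sufficiently large integer $k$ there is $\lambda_0>0$ with the following property. For each $\lambda\in(0,\lambda_0]$ there are smooth real functions $U,\varphi_1,\varphi_k$ on $\TT$, with $\int_\TT U=0$, and a level $y_*$ such that the following hold, with $c_*=U(y_*)$ and with constants independent of $\lambda$.
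\begin{enumerate}
\item[(i)] We have $-U''=mU$ for a smooth function $m$ with $0\le m\le C$. Moreover $|m'|\le C_\beta m^{1-\beta}$ for all $\beta\in(0,1)$, and
\[
\int_\TT m\varphi^2\le\frac45\int_\TT(\varphi'^2+\varphi^2)\qquad\text{for all }\varphi\in H^1(\TT).
\]
\item[(ii)] We have $U'=-1$ and $m=0$ for $|y-y_*|\le\frac3{20k}$.
\item[(iii)] The functions $\varphi_1(y)\cos(x-(c_*+\lambda)t)$ and $\varphi_k(y)\cos(k(x-c_*t))$ are stream functions of solutions of \eqref{eq.lin}. For $\ell\in\{1,k\}$ we have $\varphi_\ell(y_*)=1$, and $\chi_\ell=\varphi_\ell''-\ell^2\varphi_\ell$ satisfies $|\chi_\ell|+|\chi_\ell'|\le Cm^{1/2}$.
\item[(iv)] The Fourier coefficients of $U,\varphi_1,\varphi_k$ are bounded by $Ce^{-c|n|^{\gamma'}}$ for some $\gamma'>\gamma$.
\end{enumerate}
\end{prop}

We now fix $\alpha_1,\alpha_2$, and then an integer $k\ge R$ for which Propositions~\ref{prop.kick} and~\ref{prop.modes} apply. For large $J$ we set
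\begin{equation}\label{eq.parameters}
T=J^{2+\eps},\qquad\lambda=\frac{\pi J}T,\qquad\delta=\lambda^2,\qquad\text{so that}\qquad\delta T=\pi^2J^{-\eps}\to0 .
\end{equation}
With the functions given by Proposition~\ref{prop.modes} for this $\lambda$, we define
\begin{gather}
\Psi=\frac{\alpha_1}k\varphi_1(y)\cos\big(x-(c_*+\lambda)t\big)+\frac{\alpha_2}{k^2}\varphi_k(y)\cos\big(k(x-c_*t)\big),\notag\\
\overline\Omega_J=-U'(y)+\delta\,\Delta\Psi|_{t=0}+\delta^2\sin x .\label{eq.target}
\end{gather}
The last term is the marker. The bound \eqref{eq.gevrey} follows from (iv). For $i=1,2,3$, let $\Sigma_i$ be the strip $|y-y_*|\le i/(20k)$. The fourth statement says that the waves persist up to time $T$.

\begin{prop}\label{prop.stab}
Let $J$ be large, and let $\Omega_0\in C^1$ have zero mean and satisfy $\|\Omega_0-\overline\Omega_J\|_{L^\infty}\le\delta^2$. Write the velocity of the solution as $u=(U,0)+\delta\nabla^\perp\Psi+w$. Then for $0\le t\le T$ and $z,z'\in\Sigma_1$,
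\[
|w(t,z)|\le C\delta^2T,\qquad|w(t,z)-w(t,z')|\le C\delta^2T\big(|z-z'|+e^{-T}\big).
\]
\end{prop}

\subsection{Proof of Theorem~\ref{thm.det}}

Since $\delta^2=\pi^4J^{-4-4\eps}$, the hypothesis gives, for large $J$,
\begin{equation}\label{eq.tolerance}
\|\Omega_0-\overline\Omega_J\|_{L^\infty}\le\frac{\delta^2}{16k}.
\end{equation}
In particular Proposition~\ref{prop.stab} applies.

\emph{Step 1: The motion in the layer.} Lift $x$ to $\RR$ and introduce
\[
\tau=\lambda t,\qquad\xi=k(x-c_*t),\qquad p=-\frac k\lambda(y-y_*).
\]
The time $t=T$ corresponds to $\tau=J\pi$. On $\Sigma_1$ we have $U(y)-c_*=\lambda p/k$, so fluid particles there satisfy
\begin{equation}\label{eq.scaled}
\begin{aligned}
\frac{\mathrm d\xi}{\mathrm d\tau}&=p-k\lambda\,\partial_y\Psi+\frac k\lambda w_1,\\
\frac{\mathrm dp}{\mathrm d\tau}&=\alpha_1\varphi_1(y)\sin\Big(\frac\xi k-\tau\Big)+\alpha_2\varphi_k(y)\sin\xi-\frac k\delta w_2,
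\end{aligned}
\end{equation}
where $y=y_*-\lambda p/k$.

Let $w^\flat$ be the spatial mollification of $w$ at scale $e^{-T}$. By Proposition~\ref{prop.stab}, on the strip $|y-y_*|\le1/(40k)$ we have
\[
|w^\flat|+|\nabla w^\flat|\le C\delta^2T,\qquad|w-w^\flat|\le C\delta^2Te^{-T}.
\]
Replace $w$ by $w^\flat$ in \eqref{eq.scaled}. On every fixed compact set of the $(\xi,p)$-plane, the resulting vector field differs from that of \eqref{eq.model} by $O(\lambda+\delta T)=o(1)$ in $C^1$, uniformly in $\tau\in[0,J\pi]$. Let $M_j^\flat$ be its flow from time $j\pi$ back to time $(j-1)\pi$, in the coordinates \eqref{eq.XY}. Then $M_j^\flat-S_j\to0$ in $C^1(B)$, uniformly in $1\le j\le J$. The trajectories involved remain in a fixed compact set, hence within $O(\lambda)$ of the level $y_*$.

Let $M_j$ be the corresponding map for the true flow. Gr\"onwall's inequality on an interval of length $\pi$ gives $|M_j-M_j^\flat|\le Ce^{-T}$ on $B$. Since $T\ge J^2$, Proposition~\ref{prop.kick} shows that the maps $M_j$ satisfy \eqref{eq.admissible} for large $J$.

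\emph{Step 2: Oscillation of the vorticity.} At $t=0$, a point $(X_0,Y_0)\in B$ has $x=(X_0+Y_0)/(2k)\in[-1,1]$ and lies in $\Sigma_1$. There $\overline\Omega_J=1+\delta^2\sin x$, by (ii) and (iii) of Proposition~\ref{prop.modes}. If $\pm\frac12(X_0+Y_0)\ge\frac14$, then $\pm\sin x\ge1/(8k)$, and \eqref{eq.tolerance} gives
\[
\pm(\Omega_0-1)\ge\frac{\delta^2}{16k}.
\]
Let $g(X,Y)$ be the function $\Omega(T)$ written in the coordinates \eqref{eq.XY} at $\tau=J\pi$. The vorticity is transported, so $g=\Omega_0\circ M$ on each interval $I$ of Proposition~\ref{prop.horseshoe}. Hence the values of $g$ on the two end subintervals of $I$ differ by at least $\delta^2/(8k)$.

On each horizontal segment, at least half of the $N^J$ intervals have length at most $\ell_J=4RN^{-J}$. Integrating over pairs of points in their two end subintervals, and then over $Y$, we find
\[
\int_{-\ell_J}^{\ell_J}\int_B|g(X+b,Y)-g(X,Y)|^2\dee X\dee Y\dee b\ge c\,\delta^4N^JL^{-2J}.
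\]
Thus for some $|b|\le\ell_J$ the inner integral is at least $c\,\delta^4(N/L)^{2J}=c\,\delta^47^{-2J}$.

\emph{Step 3: Conclusion.} The map $(X,Y)\mapsto(x,y)$ is affine with Jacobian $\lambda/(\pi k^2)$, and it is injective from $B$ to $\TT^2$. It turns the shift $X\mapsto X+b$ into a translation by a vector $\mathbf b$ with $|\mathbf b|\le\ell_J$. Therefore, for every $\Lambda$,
\[
c\lambda^{1/2}\delta^2\,7^{-J}\le\norm{\Omega(T,\cdot+\mathbf b)-\Omega(T)}_{L^2}
\le\Lambda\ell_J\norm{\Omega_0}_{L^2}+2\norm{\Pi_{>\Lambda}\Omega(T)}_{L^2}.
\]
For $\Lambda=(N/8)^J$ the first term on the right is at most $C8^{-J}$. Since $\lambda$ and $\delta$ are constant multiples of fixed powers of $J$, the theorem follows. \qed

\section{The spectral argument}\label{sec.spectral}

In this section we prove Proposition~\ref{prop.modes}. The profile is a smoothed triangular wave whose top has been cut off. The two waves are the odd and the even mode carried by the two corners of the cut.

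\emph{Step 1: The profiles.} Choose an integer $P$ with $\gamma'\coloneqq P/(P+1)>\gamma$. Let $\rho(y)=c\exp(-(1-y^2)^{-P})$ for $|y|<1$ and $\rho(y)=0$ otherwise, normalized to have integral one. This function is in the Gevrey class of order $1/\gamma'$, and $|\rho'|\le C_\beta\rho^{1-\beta}$ for all $\beta\in(0,1)$. Put $\rho_\vartheta=\vartheta^{-1}\rho(\cdot/\vartheta)$. We consider parameters
\[
d=\frac Dk,\qquad h=\frac Hk,\qquad(D,H)\in\mathcal R=\Big[\frac15,3\Big]\times\Big[\frac14,2\Big],\qquad0<\vartheta\le\frac1{20k}.
\]
Let $W$ be the periodic function equal to $U_*-\max(|y|-d,0)$ on $[-\pi,\pi]$, where $U_*=(\pi-d)^2/(2\pi)$ makes its mean zero. Set $U=W*\rho_\vartheta$. Then $U$ is even and
\[
-U''=\rho_\vartheta(y-d)+\rho_\vartheta(y+d)-2\rho_\vartheta(y-\pi),
\]
where the three terms have disjoint supports. On the first two supports $U$ is within $\vartheta$ of $U_*$, and on the third it is within $\vartheta$ of $U_*-\pi+d$. On $[d+\vartheta,\pi-\vartheta]$ we have $U=U_*-(y-d)$. We take $y_*=d+h$, so that $c_*=U_*-h$.

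\emph{Step 2: The stability condition.} Let $m=-U''/U$ on the support of $U''$, and $m=0$ elsewhere. For large $k$ this is a sum of three disjoint bumps multiplied by smooth positive factors. This gives the pointwise bounds in (i), and (ii) holds because $h-\vartheta\ge1/(5k)$.

As $k\to\infty$ we have $U_*\to\pi/2$. Since $H^1(\TT)\subset C^{1/2}(\TT)$, it follows that
\[
\int_\TT m\varphi^2\longrightarrow\frac4\pi\big(\varphi(0)^2+\varphi(\pi)^2\big),
\]
uniformly in the parameters and in $\varphi$ in the unit ball of $H^1$. Minimizing with prescribed values at the endpoints gives
\[
\int_0^\pi(\varphi'^2+\varphi^2)\ge\frac{(\varphi(0)^2+\varphi(\pi)^2)\cosh\pi-2\varphi(0)\varphi(\pi)}{\sinh\pi}\ge\tanh\Big(\frac\pi2\Big)\big(\varphi(0)^2+\varphi(\pi)^2\big),
\]
and the same holds on $[\pi,2\pi]$. As $\frac2\pi\coth\frac\pi2<0.7$, we obtain (i) for large $k$.

\emph{Step 3: The two modes.} For $h'\in[\frac1{5k},\frac2k]$, let $q_{h'}=-U''/(U-U_*+h')$ on the support of $U''$, and $q_{h'}=0$ elsewhere. This function is smooth, even and nonnegative. If
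\begin{equation}\label{eq.rayleigh}
-\varphi''+\ell^2\varphi=q_{h'}\varphi,
\end{equation}
then $\varphi(y)\cos(\ell(x-(U_*-h')t))$ is the stream function of a solution of \eqref{eq.lin}. Define
\[
\mu_1(d,h')=\max_{\varphi\text{ odd}}\frac{\int q_{h'}\varphi^2}{\int(\varphi'^2+\varphi^2)},\qquad
\mu_k(d,h')=\max_{\varphi\text{ even}}\frac{\int q_{h'}\varphi^2}{\int(\varphi'^2+k^2\varphi^2)},
\]
where the maxima are over nonzero $\varphi\in H^1(\TT)$. Both are continuous functions of $(d,h')$.

If $\mu_\ell=1$, then a maximizer solves \eqref{eq.rayleigh}. Replacing it by $|\varphi|$ on $[0,\pi]$ and extending by parity, we may assume that it is nonnegative on $(0,\pi)$. It is then positive there, by uniqueness for \eqref{eq.rayleigh}. So it suffices to solve
\begin{equation}\label{eq.tuning}
\mu_1(d,h-\lambda)=1,\qquad\mu_k(d,h)=1 .
\end{equation}

Fix $k$ and let $\vartheta\to0$. Uniformly in $(D,H)\in\mathcal R$ and in $\varphi$ in the unit ball of $H^1$,
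\[
\int q_h\varphi^2\longrightarrow\frac{\varphi(d)^2+\varphi(-d)^2}h+\frac{2\varphi(\pi)^2}{\pi-d-h}.
\]
The Dirichlet and Neumann Green functions on $[0,\pi]$ then give the limits
\[
\mu_1(d,h)\to\frac{\sinh d\,\sinh(\pi-d)}{h\sinh\pi},\qquad
\mu_k(d,h)\to\frac{\cosh(kd)\cosh(k(\pi-d))}{hk\sinh(k\pi)}+O(k^{-1}).
\]
The error $O(k^{-1})$ accounts for the term containing $\varphi(\pi)^2$. As $k\to\infty$, these limits converge uniformly on $\mathcal R$ to
\[
\frac DH\qquad\text{and}\qquad\frac{1+e^{-2D}}{2H}.
\]
The first function is at most $4/5$ on the side $D=1/5$ and at least $3/2$ on the side $D=3$. The second is at least $2$ on the side $H=1/4$ and at most $1/2$ on the side $H=2$.

Take $k$ large, then $\vartheta$ small, then $\lambda_0\le1/(20k)$ small. For $0\le\lambda\le\lambda_0$, the function $\mu_1(d,h-\lambda)-1$ has opposite signs on the first pair of sides, and $\mu_k(d,h)-1$ has opposite signs on the second pair. By the Poincar\'e--Miranda theorem, \eqref{eq.tuning} has a solution in $\mathcal R$. We let $\varphi_1$ and $\varphi_k$ be the corresponding maximizers, normalized by $\varphi_\ell(y_*)=1$.

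\emph{Step 4: Uniform bounds.} The parameters $k$ and $\vartheta$ are now fixed, and the solutions $(D,H,\lambda)\in\mathcal R\times[0,\lambda_0]$ of \eqref{eq.tuning} form a compact set. The functions $\varphi_1$ and $\varphi_k$ are multiples of the solutions of \eqref{eq.rayleigh} with Cauchy data $(0,1)$ and $(1,0)$ at $y=0$. These solutions depend continuously on the parameters and do not vanish at $y_*$. Hence $\varphi_1$ and $\varphi_k$ are bounded in $C^1$, uniformly in $\lambda$.

We have $\chi_\ell=-q_{h'}\varphi_\ell$ for the relevant $h'$, and $|q_{h'}|+|q_{h'}'|\le Cm^{1/2}$ by the bound on $\rho'$. This proves (iii). Finally, bounded sets of a Gevrey class are preserved by products, by division by functions bounded away from zero, and by solving linear differential equations with bounded Cauchy data. So $U$, $\varphi_1$ and $\varphi_k$ are bounded in the Gevrey class of order $1/\gamma'$, which gives (iv). \qed

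\section{The perturbative argument}\label{sec.perturbative}

In this section we prove Proposition~\ref{prop.stab}. Set $F=\Delta\Psi$ and write
\[
\Omega=-U'+\delta F+f,\qquad\Delta\psi=f,\qquad w=\nabla^\perp\psi,\qquad v=\delta\nabla^\perp\Psi+w .
\]
Then $\norm{f(0)}_{L^\infty}\le2\delta^2$. Since $F$ solves \eqref{eq.lin} and $-U''=mU$, we have
\begin{equation}\label{eq.f}
\partial_tf+U\partial_x(f+m\psi)=-v\cdot\nabla f-\delta\,v\cdot\nabla F .
\end{equation}
Arnold's form for the left-hand side has the weight $1/m$, which is infinite on most of the torus. We regularize it at a level that is harmless up to time $T$.

\emph{Step 1: The energy.} Let $\eta=T^{-2}$ and $m_\eta=m+\eta$. Let $\psi_{\ne}$ be $\psi$ minus its average in $x$, and define
\[
\norm f_*^2=\int_{\TT^2}\frac{f^2}{m_\eta},\qquad Q=\norm f_*^2-\norm{\nabla\psi_{\ne}}_{L^2}^2 .
\]
By Proposition~\ref{prop.modes}(i) and Poincar\'e's inequality in $x$, we have $\int m_\eta\psi_{\ne}^2\le\frac9{10}\norm{\nabla\psi_{\ne}}_{L^2}^2$ for large $J$. Hence
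\[
\norm{\nabla\psi_{\ne}}_{L^2}^2=-\int f\psi_{\ne}\le\Big(\frac9{10}\Big)^{1/2}\norm f_*\norm{\nabla\psi_{\ne}}_{L^2},
\]
and therefore
\[
\tfrac1{10}\norm f_*^2\le Q\le\norm f_*^2 .
\]
We also have $\norm\psi_{H^1}\le C\norm f_{L^2}\le C\norm f_*$, and $\norm{f(0)}_*\le C\delta^2T$.

\emph{Step 2: The energy estimate.} With $G=f/m_\eta+\psi_{\ne}$ we have $\frac12Q'=\int G\,\partial_tf$. Equation \eqref{eq.f} can be written as
\[
\partial_tf=-Um_\eta\partial_xG+\eta U\partial_x\psi-v\cdot\nabla f-\delta\,v\cdot\nabla F .
\]
The first term contributes zero, since $Um_\eta$ does not depend on $x$. For the second term, $\int U\psi_{\ne}\partial_x\psi=0$ and $\eta/\sqrt{m_\eta}\le\sqrt\eta$, so that
\[
\Big|\eta\int GU\partial_x\psi\Big|\le C\sqrt\eta\,\norm f_*^2=CT^{-1}\norm f_*^2 .
\]
Fix $\beta=\eps/13$. For the third term we integrate by parts, and use $\operatorname{div}v=0$ and $|m'|/m_\eta\le C\eta^{-\beta}$:
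\[
\Big|\int G\,v\cdot\nabla f\Big|
\le\frac12\int\frac{|m'|}{m_\eta^2}|v|f^2+\int|f||v||\nabla\psi_{\ne}|
\le CT^{2\beta}\norm v_{L^\infty}\norm f_*^2 .
\]
For the last term, $|\nabla F|\le Cm^{1/2}$ by Proposition~\ref{prop.modes}(iii), and thus
\[
\Big|\delta\int G\,v\cdot\nabla F\Big|\le C\delta\norm f_*\norm v_{L^2}\le C\delta\norm f_*\big(\delta+\norm f_*\big).
\]
Altogether,
\begin{equation}\label{eq.energy}
Q'\le C\big(T^{-1}+\delta+T^{2\beta}\norm v_{L^\infty}\big)Q+C\delta^2\sqrt Q .
\end{equation}

\emph{Step 3: Bootstrap.} Let $[0,T_*]$ be the largest subinterval of $[0,T]$ starting at $0$ on which $\norm f_{L^2}\le\delta$. The conservation of $\norm\Omega_{L^\infty}$ gives $\norm f_{L^\infty}\le C$. Interpolating with $q=2/(1-\beta)$, we find on $[0,T_*]$
\begin{equation}\label{eq.vbound}
\norm v_{L^\infty}\le C\delta+C\norm f_{L^q}\le C\delta^{1-\beta}.
\end{equation}
By \eqref{eq.parameters} we have $T\le\delta^{-1}\le J^4$ for large $J$, so that
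\begin{equation}\label{eq.small}
T^{1+2\beta}\delta^{1-\beta}\le\delta T\cdot\delta^{-3\beta}\le CJ^{-\eps+12\beta}\longrightarrow0 .
\end{equation}
Gr\"onwall's inequality in \eqref{eq.energy} now gives
\begin{equation}\label{eq.L2}
\norm{f(t)}_{L^2}\le C\sqrt{Q(t)}\le C\delta^2T\qquad\text{for }0\le t\le T_* .
\end{equation}
The right-hand side is $o(\delta)$, and hence $T_*=T$ for large $J$.

\emph{Step 4: The velocity in the strip.} The vertical component of $u$ is that of $v$. By \eqref{eq.vbound} and \eqref{eq.small}, every particle moves vertically by $o(1)$ during $[0,T]$. A particle that is in $\Sigma_2$ at some time $t\le T$ therefore started in $\Sigma_3$. On $\Sigma_3$ we have $\Omega=1+f$ at all times, and $\Omega$ is transported. It follows that
\[
|f|\le2\delta^2\qquad\text{on }[0,T]\times\Sigma_2 .
\]
Now split $w=\mathcal K*(f\mathbf 1_{\Sigma_2})+\mathcal K*(f\mathbf 1_{\TT^2\setminus\Sigma_2})$. The kernel is smooth away from the origin, so by \eqref{eq.L2} the second term is $O(\delta^2T)$ in $C^1(\Sigma_1)$. The first term is $O(\delta^2)$ in $L^\infty$. We bound its increments by \eqref{eq.loglip} and the elementary inequality $r\log(e+1/r)\le CT(r+e^{-T})$ for $r>0$. This proves the proposition. \qed

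\section{The horseshoe argument}\label{sec.horseshoe}

\subsection{Proof of Proposition~\ref{prop.kick}}

Put $\xi=\zeta+\alpha_1\sin\tau$, and let primes denote derivatives in $\tau$. Then \eqref{eq.model} becomes
\[
\zeta''=\alpha_2\sin(\zeta+\alpha_1\sin\tau)+\alpha_1\big[\sin(\xi/k-\tau)+\sin\tau\big],
\]
and \eqref{eq.XY} reads $X=\zeta-\frac\pi2\zeta'$, $Y=\zeta+\frac\pi2\zeta'$. For fixed $\alpha_1$ and $\alpha_2$, the bracket tends to zero in $C^1$ on bounded sets as $k\to\infty$. It is therefore enough to prove the estimate, with $\frac18$ in place of $\frac14$, for the phase-modulated pendulum
\begin{equation}\label{eq.pendulum}
\zeta''=\alpha_2\sin(\zeta+\alpha_1\sin\tau).
\end{equation}

We take $\alpha_1\in\frac\pi4+2\pi\mathbb N$ and $\alpha_2=\frac K\pi\sqrt{\alpha_1/2\pi}$, and we let $\alpha_1\to\infty$. On the interval $[(j-1)\pi,j\pi]$, with midpoint $\tau_j$, define
\[
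\Gamma(\tau)=\sqrt{\frac{\alpha_1}{2\pi}}\int_{(j-1)\pi}^\tau e^{i\alpha_1\sin\tau'}\dee\tau' .
\]
The phase has a single critical point on this interval, at $\tau_j$, and it is non-degenerate. By van der Corput's lemma, $\Gamma$ is bounded uniformly in $\alpha_1$. By stationary phase, and because $e^{\pm i(\alpha_1-\pi/4)}=1$, we have $\Gamma(\tau)\to0$ for $\tau<\tau_j$ and $\Gamma(\tau)\to1$ for $\tau>\tau_j$.

Equation \eqref{eq.pendulum} is $\zeta''=\frac K\pi\operatorname{Im}(e^{i\zeta}\Gamma')$. In terms of $V=\zeta'-\frac K\pi\operatorname{Im}(e^{i\zeta}\Gamma)$ it becomes
\[
\zeta'=V+\frac K\pi\operatorname{Im}(e^{i\zeta}\Gamma),\qquad
V'=-\frac K\pi\operatorname{Re}(e^{i\zeta}\Gamma)\Big(V+\frac K\pi\operatorname{Im}(e^{i\zeta}\Gamma)\Big).
\]
This vector field is smooth in $(\zeta,V)$, grows at most linearly, and involves $\Gamma$ but not $\Gamma'$. Since $\Gamma$ converges boundedly and almost everywhere, Gr\"onwall's inequality shows that the flow, forward or backward, converges in $C^1$ on compact sets. The change of variables between $\zeta'$ and $V$ also converges at both endpoints.

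In the limit system $\zeta$ and $V$ are continuous, and $\zeta'$ is constant on each side of $\tau_j$. At $\tau_j$, the velocity $\zeta'$ jumps by $\frac K\pi\sin\zeta(\tau_j)$. If the coordinates at time $(j-1)\pi$ are $(X,Y)$, then $\zeta(\tau_j)=Y$ and the incoming velocity is $(Y-X)/\pi$. The forward map is therefore
\[
(X,Y)\longmapsto(Y,\;2Y-X+K\sin Y),
\]
whose inverse is $S$. It remains to fix $\alpha_1$ large enough for both parities of $j$. \qed

\subsection{Proof of Proposition~\ref{prop.horseshoe}}

Call a continuous path in $B$ a \emph{crossing} if its endpoints lie on the two sides $X=-R$ and $X=R$. We claim that, for every $j$, each crossing contains $N$ non-overlapping subpaths whose images under $M_j$ are crossings contained in $\{|Y|\le R-1\}$.

Let $x_0<\dots<x_N$ be the odd multiples of $\pi/2$ in $[-R+2,R-2]$. Orient the path from left to right. For $1\le i\le N$, consider the subpath that ends at the first visit to $X=x_i$ and starts at the last preceding visit to $X=x_{i-1}$. These subpaths do not overlap, and $X\in[x_{i-1},x_i]$ along the $i$-th one.

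By \eqref{eq.admissible}, the second coordinate of $M_j$ along such a subpath has modulus at most $R-1$. At its two endpoints $\sin X$ takes the values $1$ and $-1$. There the first coordinate of $M_j$ has the sign of $\sin X$ and modulus at least $K-3R-\frac12>R$. The image of the subpath therefore contains a crossing, which proves the claim.

Apply the claim to a horizontal segment, with $M_J,M_{J-1},\dots,M_1$ in turn. We obtain $N^J$ non-overlapping intervals $I$ whose successive images all stay in $B$. This is (i). The map $M$ sends the endpoints of $I$ to points with $X_0=R$ and $X_0=-R$, and with $|Y_0|\le R-1$. So $\frac12(X_0+Y_0)$ is at least $\frac12$ at one endpoint and at most $-\frac12$ at the other.

Finally, let $Z,Z'\in I$ with $|Z-Z'|\le\frac18L^{-J}$. Iterating the second bound in \eqref{eq.admissible} gives
\[
|M(Z)-M(Z')|\le L^J\Big(\frac18L^{-J}+\frac1{16}L^{-J}\Big)<\frac14 .
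\]
In particular, no point of $I$ is within $\frac18L^{-J}$ of both endpoints, and (ii) follows. \qed

\section{Genericity}\label{sec.generic}

We prove Corollary~\ref{cor.generic}. For $t,s>0$ and $a=(a_n)\in h^\sigma$, let $\mathcal N_{t,s}(a)=\EE\norm{\Omega^\omega(t)}_{H^s}$.

The function $\mathcal N_{t,s}$ is lower semicontinuous on $h^\sigma$. Indeed, let $a^i\to a$, and pass to a subsequence along which $\mathcal N_{t,s}(a^i)$ tends to its lower limit. Build all the data from the same variables $g_n$. By Lemma~\ref{lem.ball}(i), along a further subsequence the data converge almost surely in $L^\infty$. By Yudovich's stability estimate \cite{Yud63}, the velocities at time $t$ converge in $L^2$, so each Fourier coefficient of the vorticity converges. Fatou's lemma, applied to the sum and then to the expectation, gives the claim.

It follows that, for $s>0$, $0<\theta<2/3$ and $l\in\mathbb N$, the set
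\[
\mathcal O_{s,\theta,l}=\big\{a\in h^\sigma:\ \mathcal N_{t,s}(a)>l\,e^{t^\theta}\text{ for some }t\ge l\big\}
\]
is open. By Theorem~\ref{thm.main}, used with an exponent in $(\theta,2/3)$, it contains every element of $h^\sigma$ that satisfies Assumption~\ref{assump.an} with some regularity index larger than $7$.

Such elements are dense. To see this, truncate a given sequence to finitely many modes. Then replace each vanishing coefficient with $n\ne0$ by $\eps'\langle n\rangle^{-\sigma-9}$, where $\eps'>0$ is small. By Baire's theorem, the intersection of the sets $\mathcal O_{s,\theta,l}$ over rational $s,\theta$ and integers $l$ is a dense $G_\delta$ set. The conclusion for all $s$ and $\theta$ follows by monotonicity. \qed

\end{document}
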